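\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newcommand{\MY}{\mathrm{MY}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\fm}{\mathfrak m}

\title{Hyperbolicity and the defect in the Miyaoka-Yau inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that on a compact K\"ahler manifold with ample canonical bundle, the cotangent bundle is ample outside an algebraic subset whose degree is at most a dimensional constant times the defect in the Miyaoka-Yau inequality. As a consequence, the Green-Griffiths-Lang conjecture holds in every dimension for manifolds whose Chern numbers lie in an explicit neighborhood of the Miyaoka-Yau bound. The proof is by reduction to positive characteristic.
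\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected K\"ahler manifold of dimension $n\geq 2$ whose canonical bundle $K=K_M$ is ample, and put
\[
\MY(M):=\big(2(n+1)c_2(M)-nc_1(M)^2\big)\cdot(-c_1(M))^{n-2}.
\]
The Miyaoka-Yau inequality states that $\MY(M)\geq0$. We prove the following refinement.

\begin{Th}\label{main}
There is an algebraic subset $Z\subset M$ such that
\[
\MY(M)\geq (2n)^{-10n^2}\deg Z,
\]
and such that $Z$ contains
\begin{enumerate}
\item the image of every nonconstant holomorphic map $\mathbb C\to M$;
\item every subvariety of positive dimension which is not of general type;
\item every irreducible curve $C$ of geometric genus $g$ with $K\cdot C>4(n+1)(2g-2)$.
\end{enumerate}
\end{Th}

Here $Z=M$ is allowed, so the theorem concerns manifolds for which $\MY(M)$ is small compared with $K^n$. If one only asks that $Z\neq M$, the constant can be improved.

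\begin{Th}\label{ggl}
Suppose that $\MY(M)<(2n)^{-10n}K^n$. Then the curves and subvarieties in \textup{(1)--(3)} all lie in a proper algebraic subset $Z\subsetneq M$, and $M$ is Kobayashi hyperbolic modulo $Z$. In particular $M$ satisfies the Green-Griffiths-Lang conjecture.
\end{Th}

Let us fix the terminology.
\begin{enumerate}
\item The degree of an algebraic subset $Z$ is $\deg Z=\sum_V K^{\dim V}\cdot V$, where $V$ runs over its irreducible components of all dimensions.
\item A subvariety is of general type if a resolution of it has big canonical bundle.
\item $M$ is Kobayashi hyperbolic modulo $Z$ if two distinct points have positive Kobayashi pseudodistance unless both lie in $Z$.
\end{enumerate}
The conjecture of Green-Griffiths \cite{GG} and Lang \cite{Lang} predicts that on a projective manifold of general type all entire curves lie in one proper algebraic subset. Lang predicts the same for the subvarieties which are not of general type.

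The inequality $\MY(M)\geq 0$ is due to Yau \cite{Yau77}, and to Miyaoka \cite{Mi77} for surfaces. Yau also proved that equality forces $M$ to be a ball quotient. The inequality was extended to smooth minimal models of general type by Tsuji \cite{Ts} and Zhang \cite{Zh}, and to singular ones by Greb-Kebekus-Peternell-Taji \cite{GKPT}. Liu \cite{Liu} proved it for all compact K\"ahler manifolds with nef canonical bundle, using cscK metrics. For recent versions adapted to the numerical dimension, see M\"uller \cite{Mul} and Iwai-Jinnouchi-Zhang \cite{IJZ}.

These results do not describe the manifolds for which equality almost holds. One cannot expect them to resemble ball quotients topologically, since Roulleau-Urz\'ua \cite{RU} found simply connected minimal surfaces with $c_1^2/c_2$ arbitrarily close to $3$. For surfaces it is known that hyperbolicity survives. If $c_1^2>2c_2$, the cotangent bundle is ample outside a curve (Miyaoka \cite{Mi83}) and entire curves are degenerate (Lu-Yau \cite{LY}). If $c_1^2>c_2$, curves of given genus form a bounded family (Bogomolov \cite{Bo}), with explicit degree bounds (Miyaoka \cite{Mi08}), and the Green-Griffiths-Lang conjecture holds (McQuillan \cite{McQ}). For $n=2$ these ranges are much wider than ours.

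In higher dimensions, Lu-Miyaoka \cite{LM} used Chern class inequalities to bound smooth divisors of special type. Demailly \cite{De} showed that entire curves in a manifold of general type satisfy algebraic differential equations, but the base locus of these equations can dominate the manifold \cite{DR}. For $n\geq3$ we know of no earlier condition on Chern numbers, other than the equality $\MY(M)=0$, which implies the Green-Griffiths-Lang conjecture.

Both theorems follow from a statement about the cotangent bundle $\Omega$.

\begin{Th}\label{cotangent}
Let $m\geq1$ and $k\geq0$ be integers such that
\[
\varepsilon:=\frac1{n+1}-\frac{k+4n^4}{m}>0,
\]
and let $B$ be the set of points where $\Omega^{\otimes m}\otimes K^{-k}$ is not generated by its global sections.
\begin{enumerate}
\item $B$ is contained in an algebraic subset $Z$ with $\deg Z\leq(2n)^{9n^2}\varepsilon^{-n}\,\MY(M)$.
\item If $\MY(M)<(384n^7)^{-n}\varepsilon^nK^n$, then $B\neq M$.
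\end{enumerate}
\end{Th}

The number $\frac1{n+1}$ is optimal: on a compact ball quotient it is the largest $t$ for which the $\mathbb Q$-twist of $\Omega$ by $-tK$ is nef. The linear dependence on $\MY(M)$ is optimal as well, as we explain at the end of the paper.

We use the K\"ahler-Einstein metric only through the semistability of $\Omega$. After reduction modulo a large prime $p$, the Frobenius pullback $F^*\Omega$ is a quotient of a bundle $W$ of rank $n+1$ which is almost semistable. This is the inverse Cartier transform, in the sense of Ogus-Vologodsky \cite{OV}, of Simpson's Higgs bundle $\cO\oplus\Omega$ \cite{Sim}. Langer \cite{La15} used this transform to prove Bogomolov and Miyaoka-Yau inequalities in positive characteristic. We show that the intermediate cohomology of all twists of $W$ is bounded by a multiple of $\MY(M)p^n$. We then show that every component of a suitable base locus of $W$ uses up a definite amount of this cohomology.

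Several steps adapt known ideas. Restriction to hyperplane sections is used to control the cohomology of Frobenius pullbacks in \cite{La11}, and the resolutions of Lemma \ref{resolution} are those of Arapura \cite{Ar}. Detecting base loci by higher cohomology is due to de Fernex-K\"uronya-Lazarsfeld \cite{dFKL}. Differentiating sections and comparing base loci at several levels follows Ein-K\"uchle-Lazarsfeld \cite{EKL}. The use of the Frobenius trace for global generation follows Keeler \cite{Ke} and Musta\c{t}\u{a} \cite{Mus}.

Our notation is as follows. We write $T$ for the tangent bundle, $\cE(j)=\cE\otimes K^j$ for twists by powers of $K$, and $\fm_z$ for the maximal ideal of a point $z$. We set
\[
b_0=\binom{n+1}2+2,\qquad b=(n+2)b_0+1\leq3n^3,\qquad H=K^b.
\]
By Angehrn-Siu \cite{AS}, $K^{b_0}$ is globally generated. Hence $H$ is very ample \cite[Example 1.8.23]{Laz}.

\section{Proof of Theorem \ref{cotangent}}

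We begin with a regularity bound whose constants depend only on $n$.

\begin{Lemma}\label{resolution}
The bundle $T\otimes H^{2n-1}$ is globally generated. For $\cE=\Omega$ and for $\cE=T$ there is an exact sequence of vector bundles
\[
0\to\mathcal R\to\mathcal L_{n-1}\to\dots\to\mathcal L_0\to\cE\to0
\]
in which $\mathcal L_i$ is a direct sum of copies of $H^{-m_i}$, with $m_i\leq4n^2-1$.
\end{Lemma}

\begin{proof}
Since $H$ is very ample, $\Omega\otimes H^2$ is globally generated. So is
\[
T\otimes H^{2n-1}=\Lambda^{n-1}(\Omega\otimes H^2)\otimes K^{(n+2)b_0}.
\]
Griffiths' vanishing theorem \cite[Section 7.3]{Laz} says that $H^i(K\otimes\cG\otimes\det\cG\otimes L)=0$ for $i>0$ when $\cG$ is globally generated and $L$ is ample. Applied to these two bundles, it gives $H^i(\Omega\otimes H^j)=0$ for $j\geq2n+3$ and $H^i(T\otimes H^j)=0$ for $j\geq2n^2+n$. Thus $\Omega$ and $T$ are $m_0$-regular with respect to $H$, in the sense of Castelnuovo-Mumford, for $m_0=2n^2+2n$.

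If a vector bundle $\cG$ is $0$-regular, then it is globally generated, and we claim that the kernel $\cG_1$ of $H^0(\cG)\otimes\cO\to\cG$ is $(n+1)$-regular. Kodaira vanishing gives $H^i(H^{n+1-i})=0$ for $1\leq i\leq n$. The vanishing of $H^i(\cG_1\otimes H^{n+1-i})$ then follows for $i=1$ from the surjectivity of $H^0(\cG)\otimes H^0(H^n)\to H^0(\cG\otimes H^n)$, and for $i\geq2$ from the regularity of $\cG$. Iterating, we obtain the sequence with $m_i=m_0+i(n+1)\leq3n^2+2n-1\leq4n^2-1$.
\end{proof}

By the theorem of Aubin and Yau, $M$ has a K\"ahler-Einstein metric, so $\Omega$ is semistable with respect to $K$ \cite[Chapter V]{Kob}. By the restriction theorem \cite{Fl}, for a suitable large multiple $l$ of $b$ there are smooth connected subvarieties
\[
M=Y_n\supset Y_{n-1}\supset\dots\supset Y_2=S\supset Y_1=C,
\]
cut out successively by members of $|lK|$, such that $\Omega|_C$ is semistable. Put $\kappa=K\cdot C$, and let $g\geq2$ be the genus of $C$.

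We spread out $M$, the $Y_d$ and the sequences of Lemma \ref{resolution} over a finitely generated subring $R\subset\mathbb C$. After localizing $R$, we may assume that $R$ is smooth over $\mathbb Z$, and that all the smoothness, exactness, generation, very ampleness and semistability statements above hold on every geometric fiber. We may also assume that the formation of $H^0(\Omega^{\otimes m}(-k))$ commutes with base change.

Let $X$ be the fiber over a point $R\to\overline{\mathbb F}_p$, with absolute Frobenius $F$. We keep the symbols $K,H,\Omega,T,Y_d$ for the corresponding objects on $X$. \emph{From now on $p$ is large, and the constants implicit in $O(\cdot)$ may depend on all the data over $R$, and on $m$ and $k$, but not on the point $R\to\overline{\mathbb F}_p$.} By relative Serre vanishing there is a constant $c=O(1)$ with
\begin{equation}\label{serre}
H^i(Y_d,K^j)=0\qquad(i>0,\ j\geq c,\ 1\leq d\leq n).
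\end{equation}

Recall that $F^*\Omega$ has a canonical connection, for which the sections $F^*\sigma$ are horizontal. The following construction is well known.

\begin{Prop}[see \cite{DI,OV,LSZ}]\label{W}
There are a vector bundle $W$ on $X$ with a connection $\nabla$ and an exact sequence compatible with the connections
\begin{equation}\label{ext}
0\to\cO\to W\to F^*\Omega\to0
\end{equation}
with the following property. Let $e_0$ be the image of $1\in\cO$. For any local coordinates $z_1,\dots,z_n$ there are local lifts $e_i$ of $F^*dz_i$ such that
\begin{equation}\label{frame}
\nabla e_0=0,\qquad\nabla e_i=z_i^{p-1}dz_i\otimes e_0\quad(1\leq i\leq n).
\end{equation}
\end{Prop}

\begin{proof}
Since $R$ is smooth over $\mathbb Z$, the variety $X$ lifts to the Witt vectors of length two. Choose liftings $\tilde F_\alpha$ of Frobenius on an affine cover. As in \cite[Section 2]{DI}, they give $\cO$-linear maps
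\[
\zeta_\alpha=p^{-1}\tilde F_\alpha^*:F^*\Omega\to\Omega,\qquad
h_{\alpha\beta}=p^{-1}(\tilde F_\beta^*-\tilde F_\alpha^*):F^*\Omega\to\cO.
\]
The $h_{\alpha\beta}$ form a cocycle, and $(\zeta_\beta-\zeta_\alpha)(F^*\sigma)=d\,h_{\alpha\beta}(F^*\sigma)$. Moreover $\zeta_\alpha(F^*dz_i)=z_i^{p-1}dz_i+d\mu_i$ for some functions $\mu_i$. Glue the bundles $\cO\oplus F^*\Omega$ by $(f,s)\mapsto(f-h_{\alpha\beta}(s),s)$. The connections $\nabla(f,s)=(df+\zeta_\alpha(s),\nabla^{\rm can}s)$ then agree on overlaps, and we take $e_i=(-\mu_i,F^*dz_i)$.
\end{proof}

By \eqref{ext} we have $\det W=K^p$ and $c_2(W)=p^2c_2(\Omega)$. For an integer $j$ put
\[
x(j)=j+\frac p{n+1},
\]
so that $c_1(W(j))=(n+1)x(j)K$.

\begin{Lemma}\label{curve}
All Harder-Narasimhan slopes of $W(j)|_C$ are within $n(2g-2)$ of $x(j)\kappa$.
\end{Lemma}

\begin{proof}
We may take $j=0$. We first show that every nonzero subbundle $\cG\subset W|_C$ preserved by $\nabla$ has slope at most $p\kappa/(n+1)$, which is the slope of $W|_C$. By Cartier descent \cite[Theorem 5.1]{Ka}, the saturation of the image of $\cG$ in $F^*(\Omega|_C)$ is $F^*\cG'$ for a subbundle $\cG'\subset\Omega|_C$. Let $r\leq n$ be its rank.

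If $\cG$ contains $\cO$, then the semistability of $\Omega|_C$ gives
\[
\mu(\cG)\leq\frac1{r+1}\cdot\frac{pr\kappa}n\leq\frac{p\kappa}{n+1}.
\]
Otherwise $\cG\cap\cO=0$. Let $\sigma=\sum a_i\,dz_i$ be a rational section of $\cG'$. Then $\cG$ has a rational section $w=fe_0+\sum a_i^pe_i$, and by \eqref{frame}
\[
\nabla w=\Big(df+\sum a_i^pz_i^{p-1}dz_i\Big)\otimes e_0,
\]
where the form is restricted to $C$. Since $\cG$ is preserved by $\nabla$ and $\cG\cap\cO=0$, this form vanishes. Applying the Cartier operator of $C$, we find that $\sigma$ maps to zero in $\Omega_C$. So $\cG'$ lies in the conormal bundle of $C$, which is a sum of copies of $K^{-l}|_C$. Hence $\mu(\cG)\leq p\mu(\cG')<0$.

Suppose now that two consecutive Harder-Narasimhan slopes of $W|_C$ differ by more than $2g-2$, and let $\cG$ be the corresponding step of the filtration. The linear map $\cG\to(W|_C/\cG)\otimes\Omega_C$ induced by $\nabla$ vanishes for slope reasons. So $\cG$ is preserved by $\nabla$ and has slope greater than that of $W|_C$, a contradiction. As there are at most $n+1$ slopes, the lemma follows.
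\end{proof}

After increasing $c$, we conclude that
\begin{equation}\label{curvevanishing}
h^0(C,W(j))=0\ \text{ if }x(j)\leq-c,\qquad h^1(C,W(j))=0\ \text{ if }x(j)\geq c.
\end{equation}
Both numbers are $O(1)$ when $x(j)=O(1)$. We come to the key estimate. Put
\begin{equation}\label{beta}
A=4n^2b,\qquad\beta=\frac{(2A)^{n-2}}{2(n+1)}\MY(M)\leq(24n^5)^{n-2}\MY(M).
\end{equation}

\begin{Prop}\label{cohomology}
If $i\geq1$ and $x(j)\geq c$, then $h^i(X,W(j))\leq\beta p^n+O(p^{n-1})$, uniformly in $j$.
\end{Prop}

\begin{proof}
Pull back the sequences of Lemma \ref{resolution} by $F$ and restrict them to $Y_d$. They remain exact. By \eqref{serre}, the bundles $F^*\Omega(j)$ and $F^*T(j)$ have no higher cohomology on $Y_d$ once $j\geq(4n^2-1)bp+c$. Now use \eqref{ext}, Serre duality and $K_{Y_d}=K^{1+(n-d)l}|_{Y_d}$. For large $p$ we get
\begin{equation}\label{window}
H^i(Y_d,W(j))=0\quad\text{if } i>0,\ x(j)\geq Ap,\quad\text{or if } i<d,\ x(j)\leq-Ap.
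\end{equation}
For $d\geq2$ consider the sequences
\begin{equation}\label{restriction}
0\to W(j-l)|_{Y_d}\to W(j)|_{Y_d}\to W(j)|_{Y_{d-1}}\to0.
\end{equation}
Together with \eqref{window}, they give
\begin{align}
h^i(Y_d,W(j))&\leq\sum_{t\geq0}h^i(Y_{d-1},W(j-tl))&&(i<d),\label{up}\\
h^i(Y_d,W(j))&\leq\sum_{t\geq1}h^{i-1}(Y_{d-1},W(j+tl))&&(i>0).\label{down}
\end{align}
By \eqref{down}, \eqref{curvevanishing} and induction on $d$, we have $h^d(Y_d,W(j))=0$ for $x(j)\geq c$. This settles the case $i=n$. The remaining cohomology groups will be bounded for all $j$.

We start with the surface $S$. By \eqref{curvevanishing} and \eqref{restriction},
\begin{align*}
h^1(S,W(j-l))&\leq h^1(S,W(j))&&\text{if }x(j)\leq-c,\\
h^1(S,W(j))&\leq h^1(S,W(j-l))&&\text{if }x(j)\geq c.
\end{align*}
So the maximum of $h^1(S,W(j))$ is attained at some $j$ with $|x(j)|\leq c+l$. For such $j$, both $h^0(S,W(j))$ and $h^2(S,W(j))$ are $O(1)$, by \eqref{up} and \eqref{down}. Since
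\[
\big(2(n+1)c_2(W)-nc_1(W)^2\big)\cdot S=p^2l^{n-2}\MY(M),
\]
the Riemann-Roch formula, with $x=x(j)$, reads
\[
\chi(S,W(j))=(n+1)\Big(\frac{x^2K^2\cdot S-xK|_S\cdot K_S}2+\chi(\cO_S)\Big)-\frac{p^2l^{n-2}\MY(M)}{2(n+1)}.
\]
The first term is $O(1)$. Therefore
\[
h^1(S,W(j))\leq N_2:=\frac{p^2l^{n-2}\MY(M)}{2(n+1)}+O(1)\qquad\text{for all }j.
\]

Let $d\geq3$, and suppose that $h^i(Y_{d-1},W(j))\leq N_{d-1}$ for all $j$ and all $0<i<d-1$. Apply \eqref{up} for $1\leq i\leq d-2$ and \eqref{down} for $i=d-1$. Every term on the right is at most $N_{d-1}$, and by \eqref{window} at most $2Ap/l+1$ terms are nonzero. Hence $h^i(Y_d,W(j))\leq N_d:=(2Ap/l+1)N_{d-1}$ for all $j$ and all $0<i<d$. The powers of $l$ cancel in the leading term, and $N_n=\beta p^n+O(p^{n-1})$.
\end{proof}

The next lemma shows that a base point of one twist of $W$ is a base point of high order of the lower twists.

\begin{Lemma}\label{derivative}
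Let $j$ be a multiple of $b$ and let $1\leq\nu<p$. Suppose that $W(j+2nb\nu)$ is not globally generated at $z\in X$. Then there is an $\cO_z$-linear surjection $\lambda:W(j)_z\to\cO_z$ such that $\lambda(\sigma)\in\fm_z^\nu$ for every $\sigma\in H^0(X,W(j))$.
\end{Lemma}

\begin{proof}
Choose $\tau\in H^0(H)$ with $\tau(z)\neq0$, and use it to trivialize the powers of $H$ near $z$. Take coordinates centered at $z$ and the frame \eqref{frame}. There is a nonzero constant linear combination $\lambda$ of the dual frame such that $\lambda(\sigma)(z)=0$ for all global sections $\sigma$ of $W(j+2nb\nu)$.

For $\sigma\in H^0(W\otimes H^i)$ with $i\in\mathbb Z$, the section $\tau^{i+1}\nabla(\tau^{-i}\sigma)$ of $W\otimes\Omega\otimes H^{i+1}$ has no poles. Contracting it with $\xi\in H^0(T\otimes H^{2n-1})$, we obtain a section $D_\xi\sigma\in H^0(W\otimes H^{i+2n})$. By \eqref{frame}, in our trivializations
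\[
\lambda(D_\xi\sigma)\equiv\xi(\lambda(\sigma))\pmod{\fm_z^{p-1}}.
\]
Suppose that $\lambda(\sigma)$ vanishes at $z$ to order exactly $\mu$, with $1\leq\mu<p$. Its leading form has a nonzero partial derivative, and $T\otimes H^{2n-1}$ is globally generated. So we can choose $\xi$ such that $\lambda(D_\xi\sigma)$ has order exactly $\mu-1$.

If some $\sigma\in H^0(W(j))$ had $\lambda(\sigma)$ of order $\mu<\nu$, we could apply $\mu$ such operators and multiply by $\tau^{2n(\nu-\mu)}$. This would give a section of $W(j+2nb\nu)$ on which $\lambda$ does not vanish at $z$, contrary to the choice of $\lambda$.
\end{proof}

For $0<s<\frac1{n+1}$, let $j_s$ be the largest multiple of $b$ with $x(j_s)\leq sp$. Let $B_s\subset X$ be the set where $W(j_s)$ is not globally generated. Then $B_s\subset B_{s'}$ for $s'\leq s$.

\begin{Prop}\label{degree}
Fix $0<s<\frac1{n+1}$ and $0\leq e\leq n$, and put $s'=s/(4n(n+1))$. Let $\mathcal V$ be the set of irreducible components of $B_{s'}$ which have dimension $e$ and are contained in $B_s$. For large $p$,
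\[
\sum_{V\in\mathcal V}H^e\cdot V\leq2^nn!\,\beta\,\Big(\frac{8nb}s\Big)^n.
\]
\end{Prop}

\begin{proof}
We may assume that $\mathcal V$ is nonempty. Put $\nu=\lfloor sp/(8nb)\rfloor$ and $j=j_{s/2}$. For large $p$ we have $j_{s'}+2nb\nu\leq j+2nb\nu\leq j_s$. So Lemma \ref{derivative} applies to both $W(j_{s'})$ and $W(j)$ at every point of $B_s$.

The determinants of $n+1$ global sections of $W(j_{s'})$ span a space of sections of $K^q$, where
\[
q=(n+1)x(j_{s'})\leq\frac{sp}{4n}.
\]
Their common zero set is $B_{s'}$. By Lemma \ref{derivative}, they all vanish to order at least $\nu$ at every point of $B_s$. Let $f_1,\dots,f_{n-e}$ be general elements of this space; if $e=n$ we take none. Outside $B_{s'}$ their common zero set has dimension at most $e$. Hence each $V\in\mathcal V$ is an irreducible component of this zero set.

Choose general $\tau_1,\dots,\tau_e\in H^0(H)$. They cut out on $\bigcup_{V\in\mathcal V}V$ a set $\Sigma_0$ of exactly $\sum_{V\in\mathcal V} H^e\cdot V$ points, none of which lies on another component of $\{f_1=\dots=f_{n-e}=0\}$. Let $\Sigma$ be the subscheme defined by the $n$ sections
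\[
f_1,\dots,f_{n-e},\ \tau_1^\nu,\dots,\tau_e^\nu.
\]
Every $z\in\Sigma_0$ is an isolated point of $\Sigma$, and the ideal of $\Sigma$ at $z$ lies in $\fm_z^\nu$.

Let $\cK^\bullet$ be the Koszul complex of these sections tensored with $W(j)$. It lies in degrees $-n,\dots,0$, with $\cK^0=W(j)$. Each of the sections belongs to a power of $K$ with exponent at most $sp/(4n)$. So $\cK^{-i}$ is a sum of $\binom ni$ bundles $W(j')$ with $x(j')\geq sp/4-O(1)\geq c$. By Proposition \ref{cohomology},
\begin{equation}\label{coker}
\dim\operatorname{coker}\big(H^0(W(j))\to\mathbb H^0(X,\cK^\bullet)\big)\leq\sum_{i=1}^nh^i(\cK^{-i})\leq2^n\beta p^n+O(p^{n-1}).
\end{equation}

Now cover $X$ by the open sets $U=X\setminus(\Sigma\setminus\Sigma_0)$ and $U'=X\setminus\Sigma_0$. The complex is exact on $U\cap U'$, so by Mayer-Vietoris the map $\mathbb H^0(X,\cK^\bullet)\to\mathbb H^0(U,\cK^\bullet)$ is onto. On $U$ the $n$ sections have finitely many common zeros, so there the complex resolves $W(j)\otimes\cO_\Sigma$. Composing with the maps $\lambda$ of Lemma \ref{derivative}, we get a surjection
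\[
\mathbb H^0(X,\cK^\bullet)\longrightarrow\bigoplus_{z\in\Sigma_0}\cO_z/\fm_z^\nu
\]
which kills the image of $H^0(W(j))$. Each summand has dimension $\binom{\nu+n-1}n\geq\nu^n/n!$. Comparing with \eqref{coker}, we find
\[
\#\Sigma_0\leq2^nn!\,\beta\,\Big(\frac{8nb}s\Big)^n+O(p^{-1}).
\]
Since the left side is an integer, the error term can be dropped for large $p$.
\end{proof}

To return to characteristic zero, we need a statement about a bundle that does not depend on $p$.

\begin{Lemma}\label{trace}
For large $p$, the bundle $\Omega^{\otimes m}(-k)$ on $X$ is globally generated outside $B_\varepsilon$.
\end{Lemma}

\begin{proof}
Let $z\notin B_\varepsilon$. By \eqref{ext}, the bundle $\cG=((F^*\Omega)(j_\varepsilon))^{\otimes m}$ is globally generated at $z$. We have
\[
K\otimes F^*\big(\Omega^{\otimes m}(-k-1)\big)=\cG\otimes K^r,\qquad r=1-p(k+1)-mj_\varepsilon.
\]
By the definition of $\varepsilon$, $r=(4n^4-1)p+O(1)$. Since $4n^4-1>nb$, the vanishing \eqref{serre} gives
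\[
H^i(F_*K^r\otimes H^{-i})=H^i(K^{r-ibp})=0\qquad(1\leq i\leq n).
\]
Thus $F_*K^r$ is $0$-regular, and hence globally generated.

Choose a map $\cO^{\oplus N}\to\cG$ which is onto near $z$. Tensor it with $K^r$, apply the exact functor $F_*$, and compose with the surjective trace map $F_*K\to K$. We obtain
\[
(F_*K^r)^{\oplus N}\to F_*K\otimes\Omega^{\otimes m}(-k-1)\to\Omega^{\otimes m}(-k).
\]
This map is onto near $z$, and its source is globally generated.
\end{proof}

We can now prove Theorem \ref{cotangent}. By our choice of $R$, there is a closed subset $\mathcal B$ of the model of $M$ whose geometric fibers are the sets where $\Omega^{\otimes m}(-k)$ is not globally generated. Its fiber over $\mathbb C$ is $B$. By Lemma \ref{trace}, its fiber in $X$ lies in $B_\varepsilon$.

Put $\rho=4n(n+1)$ and $s_i=\varepsilon\rho^{-i}$ for $0\leq i\leq n+1$. For any $z\in B_\varepsilon$ we can choose a chain
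\[
z\in V_0\subset V_1\subset\dots\subset V_{n+1},
\]
where $V_i$ is an irreducible component of $B_{s_i}$. For dimension reasons $V_i=V_{i+1}$ for some $i\leq n$. So $B_\varepsilon$ is covered by the varieties of Proposition \ref{degree}, with $s=s_0,\dots,s_n$ and $e=0,\dots,n$. By \eqref{beta}, the sum of their degrees with respect to $H$ is at most
\[
(n+1)^22^nn!\,\beta\,\Big(\frac{8nb\rho^n}\varepsilon\Big)^n
\leq(1152n^{10})^n\rho^{n^2}\varepsilon^{-n}\MY(M)
\leq(2n)^{9n^2}\varepsilon^{-n}\MY(M).
\]
Here we used $1152n^{10}\leq(2n)^{11}$, $\rho\leq(2n)^3$ and $n\geq2$.

The right side does not depend on $p$. Algebraic subsets of bounded degree in the geometric fibers are parametrized by a scheme of finite type over $R$, by means of Chow coordinates \cite[Chapter I]{Ko}. Consider the points of $\operatorname{Spec}R$ over which the geometric fiber of $\mathcal B$ lies in an algebraic subset satisfying this degree bound. By Chevalley's theorem they form a constructible set. This set contains all closed points of large residue characteristic, so it contains the generic point. Degrees with respect to $K$ are at most those with respect to $H$, and (1) follows.

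Finally, suppose that $B=M$. Then $\mathcal B$ is the whole model, so $B_\varepsilon=X$. Proposition \ref{degree} with $s=\varepsilon$ and $e=n$ gives $b^nK^n\leq2^nn!\,\beta\,(8nb/\varepsilon)^n$. By \eqref{beta}, this implies $K^n\leq(384n^7)^n\varepsilon^{-n}\MY(M)$, which proves (2). \qed

\section{Proof of Theorems \ref{main} and \ref{ggl}}

Take $k=4n^4$ and $m=16n^4(n+1)$ in Theorem \ref{cotangent}, so that
\[
\varepsilon=\frac1{2(n+1)},\qquad\frac km=\frac1{4(n+1)}.
\]
Since $\varepsilon^{-n}\leq(2n)^{n^2}$, the set $B$ lies in an algebraic subset of degree at most $(2n)^{10n^2}\MY(M)$. Since $384n^7/\varepsilon\leq1152n^8\leq(2n)^{10}$, the hypothesis of Theorem \ref{ggl} implies $B\neq M$. It remains to show that $B$ contains everything in (1)--(3) of Theorem \ref{main}, and that $M$ is hyperbolic modulo $B$. These arguments are standard.

Let $V\not\subset B$ be a subvariety of dimension $e\geq1$, and let $\pi:\tilde V\to M$ be a resolution of it. The map $\pi^*\Omega\to\Omega_{\tilde V}$ is generically onto. So $\Omega_{\tilde V}^{\otimes m}\otimes\pi^*K^{-k}$ is generically generated by global sections, and its determinant is effective. This means that
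\[
K_{\tilde V}-\frac e{4(n+1)}\,\pi^*K
\]
is $\mathbb Q$-linearly equivalent to an effective divisor. Hence $K_{\tilde V}$ is big. For $e=1$ we get $K\cdot V\leq4(n+1)(2g(\tilde V)-2)$. This proves (2) and (3).

Next, give $K$ a Hermitian metric whose curvature is a K\"ahler form $\omega$. Let $P_1,\dots,P_N$ be a basis of $H^0(\mathrm{Sym}^m\Omega\otimes K^{-k})$, and put
\[
\Phi(v)=\Big(\sum_i|P_i(v)|^2\Big)^{1/2m},\qquad v\in T.
\]
This continuous Finsler pseudometric is nondegenerate over $M\setminus B$, and it is bounded by a multiple of $|v|_\omega$. Let $f$ be a holomorphic map from the unit disc to $M$, and put $\gamma=\Phi(f')^2$. Where $\gamma>0$, we have
\[
\frac{\partial^2}{\partial t\,\partial\bar t}\log\gamma\geq\frac km|f'|^2_\omega\geq c_0\gamma,
\]
with $c_0>0$ independent of $f$. By the Ahlfors-Schwarz lemma, $\Phi$ is bounded by a multiple of the Kobayashi-Royden pseudometric. Thus $M$ is hyperbolic modulo $B$, and every nonconstant entire curve lies in $B$. \qed

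\medskip

We close with two remarks. First, Theorem \ref{main} is sharp up to the value of the constant. Let $M$ be a smooth toroidal compactification of a noncompact ball quotient, whose boundary $D$ is a disjoint union of abelian varieties. Then $K$ is ample after passing to a suitable cover \cite{DD}, and always when $n\geq6$ \cite{BT}. The logarithmic Chern classes are numerically trivial on $D$, and they satisfy the Miyaoka-Yau equality \cite{Mum}. From $c(T)=c(T(-\log D))(1+D)$ and $K|_D=-D|_D$ we obtain
\[
\MY(M)=-nD^2\cdot(-D)^{n-2}=n\deg D.
\]
Every set $Z$ as in Theorem \ref{main} contains $D$, so $\deg Z\geq\MY(M)/n$ if $Z\neq M$. Moreover, $\MY(M)/K^n$ tends to zero along covers whose ramification along $D$ tends to infinity. So no positive threshold in Theorem \ref{ggl} can force $Z$ to be empty. The examples with small defect that we know in dimension $n\geq3$ are all built from ball quotients, but the theorems assume no such structure.

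Second, one may ask about all smooth minimal models. If $K$ is nef and not big, then $Z=M$ has degree zero, and the statement of Theorem \ref{main} reduces to the inequality of \cite{Liu}. If $K$ is nef and big but not ample, Lemma \ref{resolution} is not available, and we have not proved the statement in that case.

\end{document}
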